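# The finite-entanglement scaling exponent of critical free-fermion chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pollmann, Mukerjee, Turner and Moore predicted that the best matrix product state of bond dimension $D$ for a critical chain of central charge $c$ has energy error $D^{-2\kappa}$ per site, with $\kappa=6/(c(1+\sqrt{12/c}))$. We determine the exponent for every finite-range, translation-invariant free-fermion chain with linear Fermi points, including the critical Ising and XX chains. The prediction is asymptotically false: the correct value is $\kappa=6/(c(1+\sqrt{24/c}))$. The predicted $\kappa$ is instead the exact exponent for minimizing the density of quasiparticles. The proof rests on the Möbius invariance of fermionic entanglement.

## 1. Introduction

### 1.1 Previous results

A matrix product state (MPS) of bond dimension $D$, optimized for a critical chain, is observed to have a correlation length $\xi\sim D^\kappa$ [2]. Pollmann, Mukerjee, Turner and Moore [3] used the entanglement spectrum of [4] in a heuristic energy minimization. They obtained

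$$\text{energy error per site}\sim \xi^{-2}\sim D^{-2\kappa},\qquad \kappa=\frac{6}{c\,(1+\sqrt{12/c})}. \tag{1}$$

This remains the standard formula [5, 6]. Recent fits of $\xi$ lie somewhat below it: 1.23–1.26 instead of 1.34 for $c=1$ [7], and 1.7 instead of 2.03 for $c=1/2$ [8].

The rigorous constructions I know give polynomial bounds without a sharp exponent.

* Verstraete and Cirac [9] showed that logarithmic Rényi entropies imply polynomial bond dimension.
* Huang [10, Corollary 2] obtained local accuracy $\delta$ with $D=\tilde O(\delta^{-1-3\alpha/(1-\alpha)-c_\alpha})$, when intervals of length $\ell$ have $\alpha$-Rényi entropy at most $c_\alpha\log\ell+O(1)$.
* Cirac and Trivedi [11] obtained global error $\epsilon$ with $D=O(N^{1+2/\pi}/\epsilon^2)$ for the hopping ring of length $N$.

In the other direction, entropy arguments as in [13] see only $D\gtrsim\xi^{c/6}$. The superpolynomial lower bound of [12] applies only to Gaussian MPS. I know of no critical chain for which $\kappa$ had been determined rigorously.

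### 1.2 Setting

Each site $x\in\mathbb Z$ carries $2d$ Majorana operators $\gamma_i$, identified with $d$ qubits by the Jordan–Wigner transformation. The one-particle space is
$$\mathfrak h=\ell^2(\mathbb Z;\mathbb C^{2d})=L^2(d\theta/2\pi;\mathbb C^{2d}),\qquad f(\theta)=\sum_xf_xe^{ix\theta}.$$
A bar denotes complex conjugation in the position basis. Put $B(f)=2^{-1/2}\sum f_i\gamma_i$. For a finite matrix $g=g^*=-\bar g$, put $H(g)=\frac14\sum g_{ij}\gamma_i\gamma_j$. We write $g_N$ for the compression of an operator $g$ to the sites $0,\dots,N-1$.

The model is a finite-range, translation-invariant operator $h=h^*=-\bar h$. Its open-chain Hamiltonian is $H(h_N)$. By Rellich's theorem, the eigenvalues and orthonormal eigenvectors of the symbol $h(\theta)$ can be chosen locally analytic.

**Assumption.** All zeros of the eigenvalue branches of $h(\theta)$ are simple. Their total number, denoted $4c$, is positive.

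Then $c$ is the central charge. The critical Ising chain has $c=1/2$ and the XX chain has $c=1$. Let $Z$ be the finite set of Fermi points, where $\det h(\theta)=0$. Then $|h(\theta)|\ge \operatorname{dist}(\theta,Z)/C$.

An even state $\varphi$ has a covariance $\Gamma$, defined by $\langle f,\Gamma f'\rangle=\varphi(B(f)^*B(f'))$, and $\varphi(H(g))=-\frac12\operatorname{Tr}g\Gamma$. The ground state $\omega$ is the Gaussian state with covariance $P=1(h>0)$. We have $\bar P=P^\perp:=1-P$.

For translation-invariant $\varphi$, put $\mathcal N=P^\perp\Gamma P^\perp$ and
$$\mathcal C_q(\varphi)=\int\operatorname{tr}\big(|h(\theta)|^{q-1}\mathcal N(\theta)\big)\frac{d\theta}{2\pi},\qquad q=1,2.$$
Thus $\mathcal C_1$ is the density of quasiparticles and $\mathcal C_2$ is the excess energy per site.

A *$D$-MPS* is a unit vector on an interval with Schmidt rank at most $D$ at every cut. Let $\mathcal M_D$ be the set of translation-invariant even states whose restriction to each finite interval is a mixture of $D$-MPS. Define
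$$\delta_q(D)=\inf_{\varphi\in\mathcal M_D}\mathcal C_q(\varphi).$$
Every infinite MPS of bond dimension $D$, with any unit cell, lies in $\mathcal M_D$ after averaging over translations and parity. This averaging does not change its energy density. Equivalently, $\delta_2(D)$ is the thermodynamic limit of the least energy error per site of a $D$-MPS on the open chain.

### 1.3 New results

Put
$$u_q=1+\sqrt{12q/c},\qquad \kappa_q=\frac{6}{c\,u_q}.$$
The exponent in (1) is $\kappa_1$.

**Theorem 1.** *Under the assumption above, as $D\to\infty$,*
$$\delta_2(D)=D^{-2\kappa_2+o(1)},\qquad \delta_1(D)=D^{-\kappa_1+o(1)}.$$

| Chain | Predicted energy exponent $2\kappa_1$ | True exponent $2\kappa_2$ |
|---|---|---|
| Critical Ising | 4.069 | 3.027 |
| XX | 2.688 | 2.034 |

**Corollary 2.** *Fix $a>0$. If a $D_N$-MPS has overlap at least $a$ with a ground state of $H(h_N)$, then $D_N\ge N^{c/6+\sqrt{c/3}-o(1)}$.*

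The exponent in Corollary 2 is the one that the truncation argument of [9] yields from the conformal Rényi entropies.

**Scope.** The lower bound on $\delta_2$ covers all MPS, Gaussian or not, including uniform ones. So the two relations in (1) cannot both hold. The matching construction uses a unit cell that grows with $D$. We prove nothing about the transfer-matrix correlation length separately, the rate of the $o(1)$, or interacting chains.

### 1.4 Outline

Ares, Esteve, Falceto and de Queiroz [1] observed, for gapped chains, that Möbius maps of the unit disc preserve the Wiener–Hopf splitting. They therefore preserve the entanglement spectrum while rescaling the dispersion relation.

We apply their $SO(1,1)$ boosts at a Fermi point. In the rapidity $t\approx\log(1/|k|)$, entanglement is translation invariant, whereas energies decay like $e^{-t}$. In a state of excess energy density $\delta$, a mode of rapidity $t$ near the cut is excited with probability about $\delta e^{2t}$ at most.

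We can therefore post-select on one side of the cut, paying a factor $e^{-2}$ in probability per unit rapidity, and still be unable to tell the state from the ground state. The best such post-selection produces entanglement $cu_2/6$ per unit rapidity, and it cannot increase the Schmidt rank. In the language of [3], discarded weight costs an energy of order one, not of order $1/\xi$.

## 2. Preliminaries

Let $\Pi_x$ be the projection onto the sites $\ge x$, and let $\Pi=\Pi_0$.

### 2.1 Frames at the Fermi points

Label the $4c$ zeros by $a$. Let $\theta_a\in Z$ be the position of zero $a$ and $\sigma_a=\pm$ the sign of its slope. Each sign occurs $2c$ times, because the signature of $h(\theta)$ is periodic.

There are smooth vectors $v_a(k)$, for $k$ near $0$, with the following properties.

* For $\theta_0\in Z$, the $v_a(k)$ with $\theta_a=\theta_0$ form an orthonormal basis of the spectral subspace of $h(\theta_0+k)$ belonging to the branches that vanish at $\theta_0$.
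* $P(\theta_a+k)v_a(k)=1(\sigma_ak>0)\,v_a(k)$ for $k\ne0$.
* There is an involution $a\mapsto\bar a$ with $\theta_{\bar a}=-\theta_a$, $\sigma_{\bar a}=\sigma_a$ and $v_{\bar a}(k)=\overline{v_a(-k)}$.

For $\theta_0\notin\{0,\pi\}$, take eigenvectors at $\theta_0$ and use $\overline{h(-\theta)}=-h(\theta)$ to define them at $-\theta_0$. For $\theta_0\in\{0,\pi\}$, the analytic projections $P^\pm(k)$ onto the vanishing branches of each sign satisfy $\overline{P^\pm(-k)}=P^\pm(k)$. Apply them to real bases of $\operatorname{ran}P^\pm(0)$ and orthonormalize.

### 2.2 The rapidity coordinate

The map $z=\tanh(\zeta/2)$ sends the strip $|\operatorname{Im}\zeta|<\pi/2$ onto the unit disc. It turns the boosts of [1] into real translations. It sends $t\pm i\pi/2$ to $e^{\pm ik(t)}$, where $k(t)=2\arctan e^{-t}$.

Regarding $f$ as a function of $z=e^{i\theta}$, define
$$(Uf)_\pm(t)=\frac{f(\tanh(\zeta/2))}{2\sqrt\pi\cosh(\zeta/2)},\qquad\zeta=t\pm i\pi/2 .$$
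Then $|f|^2=2\pi\cosh t\,|Uf|^2$ and $|k'(t)|=1/\cosh t$. So on scalar functions $U$ is unitary onto $L^2(\mathbb R;\mathbb C^2)$. Let $s$ be the Fourier variable dual to $t$, and put
$$\lambda(s)=\frac1{1+e^{2\pi s}},\qquad e_R=(\sqrt\lambda,\sqrt{1-\lambda}),\qquad e_L=(\sqrt{1-\lambda},-\sqrt\lambda).$$

**Lemma 3.** *$U\Pi U^{-1}$ is the Fourier multiplier that projects onto $e_R(s)$. Also $(U\bar f)_\pm=\overline{(Uf)_\mp}$, so conjugation preserves $t$ and reverses $s$.*

*Proof.* The functions $(1-z\tanh(b/2))^{-1}$, $b\in\mathbb R$, span a dense subspace of $\operatorname{ran}\Pi$. The map $U$ sends them to multiples of the boundary values of
$$\operatorname{sech}\frac{\zeta-b}2=\int e^{is(\zeta-b)}\operatorname{sech}(\pi s)\,ds .$$
The Fourier transforms of these boundary values are proportional to $e^{-isb}\operatorname{sech}(\pi s)(e^{-\pi s/2},e^{\pi s/2})$. Their closed span is $L^2(\mathbb R)\,e_R$. The second claim follows from the definition of $U$. ∎

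Let $U_{\theta_0}$ be $U$ composed with the rotation taking $\theta_0$ to $0$. Rotations are diagonal in the position basis, so they commute with every $\Pi_x$.

## 3. The lower bound on $\delta_q(D)$

### 3.1 Test modes

**Lemma 4.** *Fix $J\in\mathbb N$, $s_0>0$ and $\varepsilon>0$. Let $w=s_0/K$ with $K$ a sufficiently large integer. For all large integers $R$ there are finitely supported vectors $r_i\in\operatorname{ran}\Pi$ and $l_i\in\ker\Pi$, $1\le i\le M$, as follows.*

*The indices $i$ are divided into groups of size $n=(1+o(1))wR/2\pi$. The groups are labelled $(a,j,\nu)$, where $a$ is a zero, $1\le j\le J$ and $1\le\nu\le K$. We call $j$ the layer.*

*(a) The vectors $r_i,l_i,\bar r_i,\bar l_i$ are orthonormal.*

*(b) The compression of $P$ to their span is within $\varepsilon$, in operator norm, of the covariance of a pure Gaussian state $\omega_0$. The state $\omega_0$ is a product over the pairs $(l_i,r_i)$. In it, the two occupation states of the mode $r_i$ have probabilities $\lambda(\nu w)$ and $1-\lambda(\nu w)$.*

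*(c) There are subspaces $V_1\subset\dots\subset V_J\subset\operatorname{ran}P^\perp$ of dimension $O(R)$ with two properties. If $f$ is a vector from (a) in a layer $\le j$, then $\operatorname{dist}(P^\perp f,V_j)\le e^{-R^2/20}$. Every unit vector $y\in V_j$ satisfies*
$$|y(\theta)|^2\le CR^4e^{(j+2)R},\qquad y(\theta)=0\ \text{ if }\operatorname{dist}(\theta,Z)<e^{-(j+2)R}.$$

*Proof.* **Construction.** Let $T_j=[jR,(j+1)R-\sqrt R]$ and $I_\nu=[(\nu-1)w,\nu w]$. We use the usual time–frequency count [16]. The positive contraction $A=1_{T_j}(t)1_{I_\nu}(s)1_{T_j}(t)$ has trace $w|T_j|/2\pi$. Its kernel is $O(1/(1+|t-t'|))$, which gives $\operatorname{Tr}(A-A^2)=O(\log R)$. Hence $L^2(T_j)$ has a subspace of dimension $n=(1+o(1))wR/2\pi$ on which
$$\|1_{\mathbb R\setminus I_\nu}\hat\chi\|\le o(1)\|\chi\|.$$

Put $W(s)=e^{-s^2}\sqrt{2\cosh\pi s}$. For $\chi$ in an orthonormal basis of this subspace, define
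$$r=U_{\theta_a}^{-1}\Big[\tfrac{W(s)}{W(\nu w)}\hat\chi(s)e_R(s)\Big]\otimes v_a(0),\qquad l=U_{\theta_a}^{-1}\Big[\tfrac{W(s)}{W(\nu w)}\hat\chi(s)e_L(s)\Big]\otimes v_a(0).$$
By Lemma 3, $r\in\operatorname{ran}\Pi$ and $l\in\ker\Pi$.

The components of $We_R$ and $We_L$ are, up to sign, the Gaussians $e^{-s^2\pm\pi s/2}$. So the components $F(t)$ of the bracketed functions are convolutions of $\chi$ with Gaussians. They are entire, and Cauchy–Schwarz gives
$$|F(t)|\le Ce^{-\operatorname{dist}(\operatorname{Re}t,\,T_j)^2/4},\qquad|\operatorname{Im}t|\le1. \tag{2}$$
The conjugate vectors obey the same bound at $-\theta_a$.

**Gram and covariance matrices.** By (2), apart from a tail of norm $O(e^{-R^2/16})$, each vector is supported within $2e^{-R/2}$ of $\theta_a$. Thus on the span of a group, $P$ acts up to $o(1)$ as the projection onto the component $\sigma_a$ of $\mathbb C^2$.

Distinct groups are orthogonal up to $o(1)$, also after applying $P$.

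* For different $a$, this follows from the supports in $\theta$ or from the orthogonality of the $v_a(0)$.
* For different $j$, it follows from (2) and the gaps between the $T_j$.
* For different $\nu$, it follows from the concentration in $s$.

In the same sense every group is orthogonal to every conjugate group, because the latter is concentrated on $s\le0$. The number of groups does not depend on $R$.

On $I_\nu$ we have $W(s)/W(\nu w)=1+O(w)$ and $e_{R,L}(s)=e_{R,L}(\nu w)+O(w)$, with constants depending only on $s_0$. So the whole Gram matrix is $1+O(w)+o(1)$.

To the same accuracy, the matrix of $P$ on the vectors $r_i,l_i$ is a direct sum over $i$. The summand is
$$\begin{pmatrix}\lambda&\sqrt{\lambda(1-\lambda)}\\ \sqrt{\lambda(1-\lambda)}&1-\lambda\end{pmatrix},\qquad \lambda=\lambda(\nu w),$$
if $\sigma_a=+$, and the complementary projection otherwise. On the conjugates, the matrix is determined by $\bar P=1-P$. These rank-one projections define $\omega_0$.

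**The spaces in (c).** On each side of each $\theta_0\in Z$, the space $\operatorname{ran}P^\perp(\theta)$ is spanned by orthonormal eigenvectors that are analytic at $\theta_0$. Let $\mathcal G_j$ consist of those $y\in\operatorname{ran}P^\perp$ such that:

* $y$ is supported on the points $\theta_0\pm k(t)$ with $\theta_0\in Z$ and $\lfloor R/2\rfloor\le t\le(j+2)R$;
* on each interval between consecutive integers in this range, the coefficients of $(U_{\theta_0}y)_\pm(t)$ in those eigenvectors are polynomials of degree $<R^2$.

A polynomial $p$ of degree $<R^2$ on a unit interval satisfies $\|p\|_\infty\le R^2\|p\|_2$, by the Legendre expansion. Also $k(t)\ge e^{-t}$ for $t\ge0$. So unit vectors of $\mathcal G_j$ satisfy the two displayed conditions in (c).

Let $f$ be a constructed vector, or its conjugate, in a layer $\le j$. The coefficients of $P^\perp f$ are products of $F(t)$ with functions that are analytic and bounded for large $\operatorname{Re}t$. On each unit interval, their Taylor polynomials about the midpoint have error $O(2^{-R^2})$. Together with (2), this gives $\operatorname{dist}(P^\perp f,\mathcal G_j)=O(e^{-R^2/16})$.

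**Orthonormalization.** Truncate each vector to finitely many sites, with error at most $e^{-R^2}$. On each side of the cut, orthonormalize the real vectors $\sqrt2\operatorname{Re}f$ and $\sqrt2\operatorname{Im}f$ layer by layer. That is, project out the earlier layers, then multiply by the inverse square root of the Gram matrix.

This changes the family by $O(w)+o(1)$ in operator norm, so (a) and (b) hold for small $w$. Each new vector is a combination, with bounded coefficients, of $O(R)$ old vectors from its own and earlier layers. So for each new $f$ in layer $j$, the vector $P^\perp f$ has an approximant in $\mathcal G_j$ within $e^{-R^2/20}$. Let $V_j\subset\mathcal G_j$ be the span of the approximants from layers $\le j$. ∎

### 3.2 Post-selection in the ground state

Fix $1<u<u_q$, $J\in\mathbb N$ and a small $\eta\in(0,1/8)$. Put $\lambda_\nu=\lambda(\nu w)$ and $\mu_\nu=\lambda(\nu w/u)$. With $\operatorname{ent}$ the binary entropy and $\operatorname{KL}$ the binary relative entropy, let
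$$\mathfrak s=\frac{2c}\pi\sum_\nu w\operatorname{ent}(\mu_\nu),\qquad \mathfrak i=\frac{2c}\pi\sum_\nu w\operatorname{KL}(\mu_\nu\|\lambda_\nu).$$
We will use
$$\int_0^\infty\log(1+e^{-x})\,dx=\int_0^\infty\frac{x\,dx}{1+e^x}=\frac{\pi^2}{12}. \tag{3}$$
As $w\to0$ and then $s_0\to\infty$, these integrals give
$$\mathfrak s\to\frac{cu}6,\qquad \mathfrak i\to\frac{c(u-1)^2}{12}<q .$$

We choose the remaining parameters in order.

1. Choose $s_0$ so that $\mathfrak s\ge cu/6-\eta$ and $\mathfrak i\le q$ for all small $w$. Then $M=4cJKn\le cJs_0R$ for large $R$.
2. Choose $\varepsilon<\lambda(s_0)/2$ so small that $C_0\varepsilon M\le\eta R$ and $2M\varepsilon^\eta\le\eta R$. Here $C_0=C_0(s_0)$ is the constant appearing below.
3. Choose $w$ as in Lemma 4, and let $R\to\infty$.

Let $\mathcal A_j$ be the algebra generated by the test modes in layers $\le j$. Let $\rho$ be the density matrix of $\omega$ on $\mathcal A_J$. Let $\rho_{\rm r}$ and $\rho_0$ be the density matrices of $\omega$ and $\omega_0$ on the right test modes. We claim that
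$$e^{-\eta R}\rho_0\le\rho_{\rm r}\le e^{\eta R}\rho_0. \tag{4}$$

Conjugation by a faithful Gaussian density matrix with covariance $\Gamma$ sends $B(f)$ to $B(Gf)$, where $G=\Gamma^{-1}-1$. Hence $Y=\rho_0^{-1/2}\rho_{\rm r}\rho_0^{-1/2}$ implements the positive matrix $G'=G_0^{-1/2}G_{\rm r}G_0^{-1/2}$.

We have $\bar G'=G'^{-1}$, and Lemma 4(b) gives $\|\log G'\|\le C_0\varepsilon$. So $Y$ is a scalar multiple of $e^{H(\log G')}$. Its extreme eigenvalues therefore have ratio at most $e^{C_0\varepsilon M}$. Since $\operatorname{Tr}\rho_0Y=1$, (4) follows.

We now project onto a type class, as in entanglement concentration [17], but we choose an atypical one. Let $Q_j$ be the projection onto the following event: in every group $(a,j,\nu)$ of layer $j$, exactly $\lfloor\mu_\nu n\rfloor$ right modes are in the occupation state of probability $\lambda_\nu$. Put
$$Q=Q_1\cdots Q_J,\qquad p_j=\omega(Q_1\cdots Q_j),\qquad p_0=1,\qquad p=p_J.$$
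Stirling's formula and (4) give, for large $R$,
$$|\log p_j+j\mathfrak iR|\le2\eta R,\qquad \log\operatorname{rank}Q=J\mathfrak sR+o(R). \tag{5}$$
The rank is taken on the right test modes.

**Lemma 5.** *The state $\tau=Q\rho Q/p$ and its right marginal $\tau_{\rm r}$ have von Neumann entropies satisfying*
$$S(\tau_{\rm r})-S(\tau)\ge JR\,(cu/6-9\eta).$$

*Proof.* The matrix $\rho_0$ is a scalar on the range of $Q$. So (4) gives $\tau_{\rm r}\le e^{2\eta R}Q/\operatorname{rank}Q$. By (5), $S(\tau_{\rm r})\ge J\mathfrak sR-3\eta R$.

By Lemma 4(b), each of the $2M$ normal modes of $\rho$ has occupation within $\varepsilon$ of $0$ or $1$. Hence
$$\operatorname{Tr}\rho^\eta\le(1+\varepsilon^\eta)^{2M}\le e^{\eta R}.$$
The state $\tau$ has the same spectrum as $\rho^{1/2}Q\rho^{1/2}/p$, which is at most $\rho/p$. Also $\log(1/p)\le(2J+1)R$. Therefore
$$S(\tau)\le\frac{\log\operatorname{Tr}\tau^\eta}{1-\eta}\le\frac{\eta R+\eta\log(1/p)}{1-\eta}\le5\eta JR .$$
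Combining the two bounds proves the lemma. ∎

### 3.3 The post-selection cannot detect a small cost

**Lemma 6.** *Let $\varphi$ be translation invariant and even, with $\mathcal C_q(\varphi)\le\delta:=e^{-q(J+4)R}$. Then, uniformly in such $\varphi$ and in $X\in\mathcal A_J$ with $\|X\|\le1$,*
$$\varphi(QXQ)=\omega(QXQ)+o(p).$$

*Proof.* For orthonormal vectors $y\in\operatorname{ran}P^\perp$, the operators $B(y)$ are canonical annihilation operators, and they annihilate the ground state. Let $\Lambda_j=\prod_yB(y)B(y)^*$, where $y$ runs over an orthonormal basis of $V_j$. These are the vacuum projections of the $V_j$. With $\Lambda_0=1$ we have $\Lambda_0\ge\Lambda_1\ge\dots\ge\Lambda_J$.

For a unit vector $y\in V_j$, Lemma 4(c) and $|h|\ge\operatorname{dist}(\theta,Z)/C$ give
$$\varphi(B(y)^*B(y))\le\int|y|^2\operatorname{tr}\mathcal N\,\frac{d\theta}{2\pi}\le CR^4e^{q(j+2)R}\delta .$$
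By the union bound for commuting projections,
$$\varphi(1-\Lambda_j)\le CR^5e^{q(j+2)R}\delta. \tag{6}$$

Let $X\in\mathcal A_j$ with $\|X\|\le1$. It is a combination of at most $2^{4M}=e^{O(R)}$ Majorana monomials, with coefficients of modulus at most one. In each monomial write
$$B(f)=B(P^\perp f)+B(P^\perp\bar f)^*,$$
and replace the two arguments by their approximants in $V_j$. This shows that $X$ is within $e^{-R^2/30}$ of the matrix algebra generated by $B(V_j)$ and its adjoints. In that algebra $\Lambda_j$ is a minimal projection, and $\omega(\Lambda_j)=1$. Therefore
$$\|\Lambda_jX\Lambda_j-\omega(X)\Lambda_j\|\le2e^{-R^2/30}. \tag{7}$$
By (5), this error is $o(p)$.

Let $\Psi$ be the GNS vector of $\varphi$. Decompose it according to the first excited layer:
$$\Psi=\Lambda_J\Psi+\sum_{j=1}^J\Psi_j,\qquad\Psi_j=(\Lambda_{j-1}-\Lambda_j)\Psi .$$
We have $\Psi_j\in\operatorname{ran}\Lambda_{j-1}$ and $Q\le Q_1\cdots Q_{j-1}\in\mathcal A_{j-1}$. So (7) gives
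$$\|Q\Psi_j\|^2\le2p_{j-1}\,\varphi(1-\Lambda_j).$$
Now use (5), (6) and $\mathfrak i\le q$:
$$\frac{\|Q\Psi_j\|^2}{p}\le CR^5\,e^{q(J-j+1)R+4\eta R}\,e^{q(j+2)R}\,\delta=CR^5e^{-(q-4\eta)R}\longrightarrow0 .$$
Thus $Q\Psi=Q\Lambda_J\Psi+o(\sqrt p)$.

Finally, $\|\Lambda_J\Psi\|\to1$ by (6). Applying (7) to $QXQ$ gives
$$\langle Q\Lambda_J\Psi,XQ\Lambda_J\Psi\rangle=\omega(QXQ)+o(p).$$
The case $X=1$ shows that $\|Q\Lambda_J\Psi\|=O(\sqrt p)$, so the cross terms are $o(p)$. ∎

### 3.4 Conclusion of the lower bound

Suppose that $\varphi\in\mathcal M_D$ and $\mathcal C_q(\varphi)\le e^{-q(J+4)R}$. Let $\tau'$ be the state $\varphi(Q\,\cdot\,Q)/\varphi(Q)$ on $\mathcal A_J$.

Take an interval containing the supports of all test modes, with a spare site on each side. Even Gaussian unitaries on its two halves move the test modes to the $2M$ qubits adjacent to the cut. Being even, these unitaries act locally on the two halves of the qubit chain.

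Local unitaries, the projection $Q$ on the right, and partial traces all preserve the property of being a mixture of vectors of Schmidt rank at most $D$ across the cut. So $\tau'$ is such a mixture. By concavity of the conditional entropy,
$$S(\tau'_{\rm r})-S(\tau')\le\log D .$$

Lemma 6 gives $\|\tau'-\tau\|_1=o(1)$. The dimension is $e^{O(R)}$, so Fannes' inequality shows that the corresponding entropies differ by $o(R)$. By Lemma 5, $\log D\ge JR(cu/6-10\eta)$.

We have shown that, for all large integers $R$,
$$\log D<JR\,(cu/6-10\eta)\quad\Longrightarrow\quad\delta_q(D)\ge e^{-q(J+4)R}.$$
Given $D$, take the least $R$ satisfying the left inequality. Let $D\to\infty$, and then let $\eta\to0$, $J\to\infty$ and $u\uparrow u_q$. This gives
$$\delta_q(D)\ge D^{-q\kappa_q-o(1)}. \tag{8}$$

## 4. The upper bound on $\delta_q(D)$

We smooth the Fermi points at the momentum scale $m=N^{-1/q}$ and truncate the resulting state on $N$ sites. We then remove the high-energy part of the truncation error with a filter of bounded bond dimension.

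### 4.1 A smoothed Fermi sea

We use the standard normal form of pure Gaussian states [14, 15]. Let $P'$ be a projection with $\bar P'=1-P'$ and with $[\Pi_x,P']$ Hilbert–Schmidt. After Bogoliubov transformations on the two sides of the cut $x$, the associated state is a product of:

* unentangled modes;
* left–right pairs of modes, with Schmidt weights $(\lambda_i,1-\lambda_i)$;
* at most one left–right pair of single Majorana operators.

Each pair of modes accounts for four singular values $\sqrt{\lambda_i(1-\lambda_i)}$ of $[\Pi_x,P']$.

For $0<\alpha<1$, define $f_\alpha$ on $[0,1/2]$ by
$$f_\alpha\big(\sqrt{\lambda(1-\lambda)}\big)=\log\big(\lambda^\alpha+(1-\lambda)^\alpha\big).$$
This function is Lipschitz away from zero, and $0\le f_\alpha(y)\le(2y^2)^\alpha$.

**Lemma 7.** *For small $m>0$ there is a projection $P_m$ with $\bar P_m=1-P_m$ and the following properties, where $T=\log(1/m)$.*

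*(a) $P_m-P$ is supported in an $h$-invariant subspace $\mathfrak l$ with $\|h|_{\mathfrak l}\|\le Cm$. All functions in $\mathfrak l$ are supported within distance $m$ of $Z$.*

*(b) For fixed $\alpha$, uniformly in $x$,*
$$\tfrac14\operatorname{Tr}f_\alpha\big(|[\Pi_x,P_m]|\big)\le\tfrac c{12}\big(\tfrac1\alpha-\alpha\big)T+o(T).$$

*Proof.* **Construction.** Embed $L^2([-m,m];\mathbb C^{4c})$ in $\mathfrak h$ by sending $F$ to the function that equals $\sum_{a:\theta_a=\theta_0}F_a(k)v_a(k)$ at $\theta_0+k$. Let $\mathfrak l$ be the image.

On $\mathfrak l$, conjugation acts by $F_a(k)\mapsto\overline{F_{\bar a}(-k)}$. In the coordinate subspaces $\sigma_a=\pm$ of $\mathbb C^{4c}$, choose orthonormal bases $b_1^\pm,\dots,b_{2c}^\pm$ fixed by $(x_a)\mapsto(\overline{x_{\bar a}})$. Choose a smooth function $\vartheta$ with $\vartheta=0$ on $[1/2,\infty)$ and $\vartheta(-y)=\pi/2-\vartheta(y)$.

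Let $P_m=P$ on $\mathfrak l^\perp$. On $\mathfrak l$, let $P_m$ project at each $k$ onto the span of the vectors
$$\cos\vartheta(k/m)\,b_j^++i\sin\vartheta(k/m)\,b_j^-,\qquad 1\le j\le2c.$$
The conjugate of this vector at $-k$ is $\sin\vartheta(k/m)\,b_j^+-i\cos\vartheta(k/m)\,b_j^-$, which is orthogonal to it. So $\bar P_m=1-P_m$, and (a) holds.

We can write $P_m=A_0+\sum_iA_i\mathcal R_i$, with a bounded number of terms. The $\mathcal R_i$ are rotations between distinct Fermi points, and the $A_i$ are multiplications by smooth matrix functions. Outside the $m$-neighbourhood of $Z$ we have $A_0=P$ and $A_i=0$ for $i\ne0$. All of these functions satisfy
$$|\partial^\ell A_i|\le C_\ell\,(m+\operatorname{dist}(\theta,Z))^{-\ell}.$$
The rotations commute with $\Pi_x$, and translating the cut only multiplies them by phases. It therefore suffices to treat $x=0$. Put $X=[\Pi,P_m]$.

**A Schatten bound.** For a Möbius automorphism $\mu$ of the disc, the unitary $f\mapsto\sqrt{\mu'}\,f\circ\mu$ commutes with $\Pi$. Hence $[\Pi,A]$ and $[\Pi,A\circ\mu]$ have the same singular values. This is the invariance of [1].

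Suppose that $A$ is supported in an arc of length $O(\varrho)$ contained in a half circle, and that $|\partial^\ell A|\le C_\ell\varrho^{-\ell}$. Compose $A$ with the boost $\tan(k/2)\mapsto\varrho\tan(k/2)$, where $k$ is measured from the centre of the arc. All derivatives of the result are bounded uniformly in $\varrho$.

The commutator of $\Pi$ with a trigonometric polynomial of degree $\ell$ has rank $O(\ell)$. So the singular values of $[\Pi,A]$ decay faster than any power, uniformly in $\varrho$. Thus $\operatorname{Tr}|[\Pi,A]|^\alpha\le C_\alpha$.

A dyadic partition of unity splits $A_0$ into $O(T)$ such pieces, as in the Schatten theory of Hankel operators [19]. Each other $A_i$ is a single piece. Since $\operatorname{Tr}|\cdot|^\alpha$ is subadditive for $\alpha\le1$,
$$\operatorname{Tr}|X|^\alpha\le C_\alpha T. \tag{9}$$
The terms with $i\ne0$ also have bounded Hilbert–Schmidt norm.

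**The main term.** The kernel of $[\Pi,A_0]$ is
$$\frac{A_0(\theta')-A_0(\theta)}{1-e^{i(\theta-\theta')}}.$$
It is $O(\min(m^{-1},|\theta-\theta'|^{-1}))$. So the region where one variable lies within $m$ of $Z$ contributes $O(1)$ to the Hilbert–Schmidt norm.

Fix a small $\varrho_0$, and let $\mathcal O_{\theta_0}=\{m<|\theta-\theta_0|<\varrho_0\}$. Let
$$\Delta_{\theta_0}=\sum_{a:\theta_a=\theta_0}\sigma_av_a(0)v_a(0)^*$$
be the jump of $P$ at $\theta_0$. The symbol $P$ is Lipschitz between its jumps. So on the remaining region, the kernel differs by a bounded function from the kernel of
$$Y=\bigoplus_{\theta_0\in Z}1_{\mathcal O_{\theta_0}}\big[\Pi,1_{(\theta_0,\theta_0+\pi)}\big]1_{\mathcal O_{\theta_0}}\otimes\Delta_{\theta_0}.$$
Hence $\|X-Y\|_2=O(1)$.

Let $\mathcal K$ be the Fourier multiplier $\sqrt{\lambda(1-\lambda)}=1/(2\cosh\pi s)$, compressed to the rapidity interval corresponding to $\mathcal O_{\theta_0}$. This interval has length $T+O(1)$. By Lemma 3, the nonzero singular values of $Y$ are those of $\mathcal K$, each repeated $8c$ times.

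Given $\eta>0$, choose a Lipschitz function $f$ that vanishes near zero and satisfies $0\le f\le f_\alpha\le f+\eta y^\alpha$. By Mirsky's inequality, the singular value sequences of $X$ and $Y$ are at bounded $\ell^2$ distance. By (9), only $O(T)$ of their terms contribute to the traces of $f$. Hence
$$\operatorname{Tr}f(|X|)=8c\operatorname{Tr}f(\mathcal K)+O(\sqrt T).$$

The Szegő theorem for truncated convolutions [18] states that
$$\operatorname{Tr}f(\mathcal K)=\frac T{2\pi}\int f\Big(\frac1{2\cosh\pi s}\Big)ds+o(T).$$
By (3),
$$\frac1{2\pi}\int f_\alpha\Big(\frac1{2\cosh\pi s}\Big)ds=\frac1{24}\Big(\frac1\alpha-\alpha\Big).$$
By (9), the remainder $f_\alpha-f$ contributes at most $\eta C_\alpha T$. Letting $\eta\to0$ proves (b). ∎

### 4.2 From overlap to energy

**Lemma 8.** *Let $g=g^*=-\bar g$ act on $N$ sites. Suppose that $\|g\|\le b$, and that its off-diagonal block at every cut has rank at most $b$. Let $E$ be the least eigenvalue of $H(g)$. Attach arbitrary ancillas to the two ends of the chain.*

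*Let $\Phi$ be a unit vector with $\langle\Phi,H(g)\Phi\rangle\le E+b$. Let $\psi$ be a unit vector with Schmidt rank at most $D$ at every cut and with $|\langle\Phi,\psi\rangle|\ge a$. Then some $2^bD$-MPS on the $N$ sites has energy at most $E+C(a,b)$.*

*Proof.* We use the Grassmann representation of Gaussian operators [20]. Expand $\exp(-H(g)/b)$ with the $\gamma_i$ treated as Grassmann variables. Then read each monomial in distinct variables as an operator. Call the result $F$.

At a given cut, the cross term of $H(g)$ is a sum of at most $b$ products $\xi_j\xi'_j$ of a left and a right linear form. Its Grassmann exponential is $\prod_j(1-\xi_j\xi_j'/b)$. So $F$ has operator Schmidt rank at most $2^b$ at every cut.

The construction commutes with real orthogonal changes of Majorana basis. In normal modes, $H(g)=\sum_k\epsilon_k(n_k-\frac12)$ with $0\le\epsilon_k\le b$. Hence
$$F=\prod_k\Big(1-\frac{\epsilon_k}b\big(n_k-\tfrac12\big)\Big)\ \propto\ e^{-G},\qquad G=\sum_k2\operatorname{artanh}\Big(\frac{\epsilon_k}{2b}\Big)n_k .$$
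The operator $G$ commutes with $H(g)$, and
$$H(g)-E\le bG\le2(H(g)-E).$$

By Markov's inequality, the component of $\Phi$ with $H(g)-E>4b/a^2$ has norm at most $a/2$. So the component of $\psi$ with $H(g)-E\le4b/a^2$ has norm at least $a/2$. It follows that $\|e^{-G}\psi\|\ge\frac a2e^{-8/a^2}$.

For $\psi'=e^{-G}\psi/\|e^{-G}\psi\|$, Jensen's inequality gives
$$e^{2\langle\psi',G\psi'\rangle}\le\langle\psi',e^{2G}\psi'\rangle=\|e^{-G}\psi\|^{-2}.$$
So $\psi'$ has energy at most $E+C(a,b)$. Measuring the two ancillas writes its restriction to the chain as a mixture of $2^bD$-MPS. One of them has at most the average energy. ∎

### 4.3 Conclusion of the upper bound

**An auxiliary Hamiltonian.** For $q=2$, let $g=h$. For $q=1$, fix an integer $L$ and let
$$g=g(h)=\sum_{j=0}^L\frac{y_jh}{h^2+y_j^2},\qquad y_j=N^{-j/L}. \tag{10}$$
Each summand has norm at most $1/2$. Also $[\Pi_x,(h\pm iy)^{-1}]$ has the same rank as $[\Pi_x,h]$. So in both cases the norm and the cut ranks of $g$ are bounded independently of $N$.

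Let $\mathcal E_g(\varphi)=-\frac12\int\operatorname{tr}(g\Gamma)\frac{d\theta}{2\pi}$ be the energy per site for $g$. Since $g$ is an odd function of $h$ with the same sign as $h$, and since $\bar\Gamma=1-\Gamma$,
$$\mathcal E_g(\varphi)-\mathcal E_g(\omega)=\int\operatorname{tr}(|g|\mathcal N)\frac{d\theta}{2\pi}\ge0. \tag{11}$$

Given a $D$-MPS $\psi$ on $N$ sites, average it over parity, repeat it periodically, and average over translations. Covariances between different blocks vanish. We thus obtain a state $\varphi_\psi\in\mathcal M_D$ with
$$\mathcal E_g(\varphi_\psi)=\langle\psi,H(g_N)\psi\rangle/N. \tag{12}$$

Let $1_N$ project onto the $N$ sites. The operator $1_Ng(1-1_N)$ has bounded trace norm. So every even state satisfies
$$\varphi(H(g_N))=-\tfrac12\operatorname{Tr}(1_Ng\Gamma1_N)+O(1). \tag{13}$$
By (11)–(13), the least eigenvalue of $H(g_N)$ is $E_N=N\mathcal E_g(\omega)+O(1)$.

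Consequently, if some $D$-MPS has energy $E_N+O(1)$, then
$$\delta_2(D)\le C/N\quad(q=2),\qquad\delta_1(D)\le CN^{-1+1/L}\quad(q=1). \tag{14}$$
For $q=2$, this is (11) and (12). For $q=1$, we also use that $|g(\epsilon)|\ge N^{-1/L}/C$ for $1/N\le|\epsilon|\le\|h\|$. The momenta at which $h(\theta)$ has an eigenvalue of modulus below $1/N$ have measure $O(1/N)$, and $\mathcal N\le1$ there.

**The trial state.** Put $m=N^{-1/q}$, so that $\log N=qT$. Let $\Phi$ be the Fock vacuum of $P_m$.

By Lemma 7(a), $g(P_m-P)$ has norm $O(m^{q-1})$ and is supported in $\mathfrak l$. The projection of a position basis vector onto $\mathfrak l$ has squared norm $O(m)$. So each diagonal entry of $g(P_m-P)$ is $O(m^q)=O(1/N)$. By (13),
$$\langle\Phi,H(g_N)\Phi\rangle\le E_N+O(1).$$

Apply the normal form at the cut $0$. If it contains a pair of single Majorana operators, adjoin a second such pair, with its halves placed at the far left and the far right. The Fock space then factorizes at the cut $0$.

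The $N$ sites generate a full matrix algebra, so they split off from the right factor. Thus $\Phi$ is a vector on the $N$ sites with one ancilla at each end.

Take $u=u_q$ and $\alpha=1/u$. Let $\pi_1\ge\pi_2\ge\cdots$ be the Schmidt weights at any of the cuts $0,\dots,N$, and put $\mathcal Z=\sum_i\pi_i^\alpha$. The adjoined pair changes $\log\mathcal Z$ by $O(1)$. So Lemma 7(b) gives
$$\log\mathcal Z\le\tfrac c{12}(u-1/u)\,T+o(T).$$

**Truncation.** We follow [9]. Fix $\eta>0$ and let $D=\lceil e^{(cu/6+\eta)T}\rceil$. Since $\pi_D^\alpha\le\mathcal Z/D$,
$$\sum_{i>D}\pi_i\le\pi_D^{1-\alpha}\mathcal Z\le\mathcal Z^uD^{1-u}\le\exp\Big[-\Big(\tfrac c{12}(u-1)^2+(u-1)\eta-o(1)\Big)T\Big].$$
This is $o(1/N)$, because $c(u-1)^2/12=q$.

Let $\Theta_x$ project onto the $D$ leading left Schmidt vectors of $\Phi$ at the cut $x$. Put $\psi=\Theta_0\Theta_1\cdots\Theta_N\Phi$. Every $\Theta_y$ with $y<x$ acts to the left of the cut $x$. So $\psi$ has Schmidt rank at most $D$ at every cut.

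For any vector $\phi$, orthogonality gives
$$\|\Phi-\Theta_x\phi\|^2\le\|(1-\Theta_x)\Phi\|^2+\|\Phi-\phi\|^2.$$
Iterating this inequality gives $\|\Phi-\psi\|^2\le(N+1)\,o(1/N)=o(1)$.

Apply Lemma 8 to the normalized $\psi$. It produces a $CD$-MPS of energy $E_N+O(1)$, where
$$D=\big\lceil N^{(1/\kappa_q+\eta)/q}\big\rceil.$$
Now use (14) and the monotonicity of $\delta_q$. Letting $N\to\infty$, then $\eta\to0$ and $L\to\infty$, gives $\delta_q(D)\le D^{-q\kappa_q+o(1)}$. Together with (8), this proves Theorem 1. ∎

## 5. Proof of Corollary 2

Let $g$ be the function in (10), and let $\Omega_N$ be the given ground state of $H(h_N)$. Since $g$ preserves signs, $\Omega_N$ is also a ground state of $H(g(h_N))$.

Decoupling the $N$ sites from the rest of the chain changes $h$ by an operator of bounded rank. By the resolvent identity, $g(h_N)-g(h)_N$ has bounded rank. Its norm is at most $L+1$. So the corresponding Hamiltonians differ by $O(1)$ in norm, and
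$$\langle\Omega_N,H(g(h)_N)\Omega_N\rangle\le E_N+O(1).$$

Apply Lemma 8 with $\Phi=\Omega_N$, and then (14). This gives $\delta_1(CD_N)\le CN^{-1+1/L}$. By (8), and since $L$ is arbitrary, $D_N\ge N^{1/\kappa_1-o(1)}$. Finally, $1/\kappa_1=c/6+\sqrt{c/3}$. ∎
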